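\documentclass[12pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1.1in,right=1.1in,top=1in,bottom=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
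\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\title{\bfseries Average size of Selmer groups of elliptic curves ordered by conductor over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\in\{2,3,4,5\}$, and let $K$ be a global function field of characteristic prime to $6n$ whose constant field is larger than an absolute constant. We prove that when elliptic curves over $K$ are taken up to Frobenius pullback and ordered by conductor, the average size of their $n$-Selmer groups is the sum of the divisors of $n$. No condition is imposed on the reduction types or on the Szpiro ratio. The main step is a bound, weighted by the size of the Selmer group, for the curves whose discriminant is larger than their conductor.
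\end{abstract}

\tableofcontents

\section{Introduction}

Let $E$ be an elliptic curve over a global field $K$, and let $n$ be an integer prime to the characteristic. The $n$-Selmer group
$$\Sel_n(E)=\ker\Big(H^1(K,E[n])\longrightarrow \prod_v H^1(K_v,E)\Big)$$
is finite, and it controls both the Mordell--Weil group and the Tate--Shafarevich group through the exact sequence
$$0\longrightarrow E(K)/nE(K)\longrightarrow \Sel_n(E)\longrightarrow \Sha(E)[n]\longrightarrow 0 .$$
To speak of the average size of $\Sel_n(E)$ one has to order the curves. For the ordering by height, the following theorem is due to Bhargava and Shankar over $\Q$, and to Bhargava, Shankar and Wang in general. We write $\sigma(n)$ for the sum of the divisors of $n$.

\begin{theorem}[\cite{BS15a,BS15b,BS13a,BS13b}, {\cite[Theorem 4 and \S5]{BSW26}}]\label{height}
Let $n\in\{2,3,4,5\}$ and let $K$ be a global field whose characteristic does not divide $6n$. When the elliptic curves over $K$ are ordered by height, the average size of $\Sel_n(E)$ is $\sigma(n)$. The same holds in any family defined by finitely many congruence conditions.
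\end{theorem}

Over function fields, upper bounds had been obtained earlier by de Jong \cite{dJ02} for $n=3$ and by Ho, Le Hung and Ngo \cite{HLN14} for $n=2$. Both papers count Selmer elements as sections of vector bundles, a method that Dao \cite{Dao17} extended to Jacobians of hyperelliptic curves.

From the point of view of $L$-functions the natural ordering is by conductor. This ordering is harder, because a curve of small conductor can have a large discriminant. Over $\Q$, Watkins \cite{Wat08} predicted that the number of curves of conductor at most $X$ has order $X^{5/6}$, and Duke and Kowalski \cite{DK00} proved the bound $O(X^{1+\epsilon})$. Counting over $\Q$ by discriminant and by conductor is the subject of the recent preprints \cite{CK26} and \cite{Con26}. A count does not by itself give a Selmer average, since a sparse set of curves could carry large Selmer groups. Shankar, Shankar and Wang \cite{SSW21} obtained the average $3$ for $\Sel_2$, in the ordering by conductor, for a subfamily over $\Q$ in which the quotient of the discriminant by the conductor is square-free and the $j$-invariant is small.

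In this article we determine the Selmer averages for the whole family over function fields with large constant field. To our knowledge no Selmer average was known over a function field for this family and this ordering.

From now on $K=\F_q(C)$, where $C$ is a smooth, projective, geometrically connected curve of genus $g$, and the characteristic is $p\geq5$. A non-isotrivial curve has infinitely many Frobenius pullbacks. They all have the same conductor and, for $p\nmid n$, the same $n$-Selmer group. We therefore consider the set $\cE$ of isomorphism classes of elliptic curves over $K$ with $j(E)\notin K^p$. Every non-isotrivial curve is an iterated Frobenius pullback of a member of $\cE$. Let $\cE(N)$ be the set of curves in $\cE$ whose conductor has degree $N$. It is finite by Szpiro's inequality, which we recall in \eqref{szpiro}. Our main result is:

\begin{theorem}\label{main}
There is an absolute constant $q_0$ with the following property. Suppose that $q\geq q_0$, that $n\in\{2,3,4,5\}$, and that $p\nmid 6n$. Then
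$$\lim_{N\to\infty}\frac{\displaystyle\sum_{E\in\cE(N)}|\Sel_n(E)|}{\displaystyle\sum_{E\in\cE(N)}1}=\sigma(n).$$
\end{theorem}

The same limit follows for the average over conductors of degree at most $N$. The case $n=5$ has consequences for ranks.

\begin{corollary}\label{ranks}
Suppose that $q\geq q_0$ and $p\geq7$, and let $N\to\infty$.
\begin{itemize}
\item[i)] The average rank in $\cE(N)$ is at most $21/20+o(1)$, and a proportion at least $19/24-o(1)$ of the curves have rank at most $1$.
\item[ii)] If $N$ is odd, then the average rank in $\cE(N)$ is at most $3/4+o(1)$. Moreover, a proportion at least $3/8-o(1)$ of the curves have rank $0$, have finite Tate--Shafarevich group, and satisfy the Birch and Swinnerton-Dyer conjecture.
\end{itemize}
\end{corollary}

We say that $E$ has height $d$ if its minimal discriminant has degree $12d$. Its index is the minimal discriminant divisor minus the conductor divisor. Let $\cE(d,m)$ be the set of curves in $\cE$ of height $d$ whose index has degree $m$. Their conductor has degree $N=12d-m$. Theorem \ref{main} is deduced from Theorem \ref{height} and the following estimate, whose proof takes up most of the paper.

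\begin{theorem}\label{uniform}
Under the hypotheses of Theorem \ref{main}, we have
$$\sum_{E\in\cE(d,m)}|\Sel_n(E)|\ll q^{10d-11m/12}=q^{5N/6-m/12}$$
for all $d$ and $m$, with an implied constant that depends only on $K$.
\end{theorem}

Discussion of the method: we treat the ranges $m>\varepsilon d$ and $m\leq\varepsilon d$ separately, for a small absolute constant $\varepsilon$. In the first range, we show that a family of curves of height $d$ and conductor degree $N$ has dimension at most $N-2d+2g+2$. The tool is the Wronskian that underlies Szpiro's inequality \cite{PS00}. Over $\mathbb{C}$, dimensions of such families were computed with Hurwitz spaces by Kloosterman \cite{Klo07}; here we must also allow fibers whose discriminant valuation is divisible by $p$. We then encode the multiplicities of the discriminant by their binary digits. This describes each family by equations of degree at most $3$ in $O(d)$ variables, so B\'ezout's theorem turns the dimension bound into a point count at an exponential cost.

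In the second range, we count sections of vector bundles by the Riemann--Roch theorem, sorting the bundles by instability and weighting them by their automorphisms, as in \cite{dJ02,HLN14,Dao17}. We only count Selmer elements that are locally trivial at the places dividing the index. At such a place they come from a Kostant section, and so the local density needs no study of integral orbits.

Discussion of the results: in Theorem \ref{uniform} it matters that $11/12>5/6$. A curve whose index has degree $m$ is given $q^{5m/6}$ times more weight by the conductor ordering than by the height ordering. A tail bound that merely tends to zero with $m$ would therefore not be enough.

\begin{remark}
The constant $q_0$ is effective and does not depend on $C$ or $p$, but our value is very large. The hypothesis $q\geq q_0$ is needed only for the range $m>\varepsilon d$. We do not prove Theorem \ref{main} for small $q$, in characteristics dividing $6n$, or over number fields.
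\end{remark}

\subsection*{Notation}
We put $k=\overline{\F}_q$ and $h=|\mathrm{Pic}^0(C)(\F_q)|$. There are exactly $h$ line bundles of each degree on $C$. For a place $v$, we write $K_v$ for the completion, $\cO_v$ for its ring of integers, $\varpi_v$ for a uniformizer, and $|v|=q^{\deg v}$. Haar measures give $\cO_v$ volume $1$. Throughout, $n\in\{2,3,4,5\}$ and $p\nmid 6n$. Implied constants may depend on $K$, while constants called absolute do not.

\section{Elliptic curves of large index}

\subsection{Weierstrass equation, height and index}

A pair $(A,B)$ of elements of a discrete valuation ring is \emph{minimal} if $\ord A<4$ or $\ord B<6$. An elliptic curve $E$ over $K$ has an equation
$$Y^2=X^3+AX+B,\qquad A\in H^0(C,\cL^{4}),\quad B\in H^0(C,\cL^{6}),$$
where $\cL$ is a line bundle on $C$, the pair $(A,B)$ is minimal at every place, and $\Delta=4A^3+27B^2\neq0$. The line bundle is unique up to isomorphism. The pair is then unique up to $(A,B)\mapsto(u^4A,u^6B)$ with $u\in\F_q^\times$.

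Since $p\geq 5$, the conductor exponent $f_v$ is $0$ if $\ord_v\Delta=0$. It is $1$ if $\ord_v\Delta>0$ and $\ord_vA=0$, and it is $2$ otherwise.

\begin{definition}
The \emph{height} of $E$ is $d=\deg\cL$. The \emph{index} of $E$ is the effective divisor $I=\sum_v\iota_v\,v$, where $\iota_v=\ord_v\Delta-f_v$. We write $\cE(d;I)$ for the set of curves in $\cE$ of height $d$ and index $I$.
\end{definition}

These definitions make sense over any extension of $\F_q$, and the degrees of the conductor and the index do not change under such an extension. The Wronskian
$$W=2A\,dB-3B\,dA$$
is multiplied by $u^{10}$ when $(A,B)$ is replaced by $(u^4A,u^6B)$, for any local unit $u$. Hence it is a section of $\cL^{10}\otimes\Omega^1_C$. When $A\neq0$ we have $d(B^2/A^3)=BW/A^4$. Thus $j(E)\notin K^p$ if and only if $W\neq0$. Note also that $W\neq0$ implies $AB\Delta\neq0$.

\subsection{Dimension of a family with given conductor}

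\begin{lemma}\label{local}
Let $R$ be a discrete valuation ring in which $6$ is invertible. Let $(A,B)$ be a minimal pair with $AB\Delta\neq0$ and $\ord\Delta>0$, and let $\iota$ be its index. If $\partial$ is a derivation of $R$ that preserves the maximal ideal, then
$$\ord(2A\,\partial B-3B\,\partial A)\geq\iota+1 .$$
\end{lemma}

\begin{proof}
Put $\Theta=2A\,\partial B-3B\,\partial A$, and let $a,b,\delta$ be the orders of $A,B,\Delta$. A direct computation gives
$$A\,\partial\Delta-3\Delta\,\partial A=27B\Theta,\qquad B\,\partial\Delta-2\Delta\,\partial B=-4A^2\Theta .$$
The derivation $\partial$ does not decrease orders, so
$$\ord\Theta\geq\delta+\max(a-b,\ b-2a).$$
In the multiplicative case $a=b=0$ and $\iota+1=\delta$. In the additive case $\iota+1=\delta-1$, so the claim can only fail if $b-a\geq2$ and $2a-b\geq2$. These inequalities force $a\geq4$ and $b\geq6$, contrary to minimality.
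\end{proof}

Taking $\partial=z\,d/dz$ for a local coordinate $z$, we see that $W$ vanishes on the index divisor. For $E\in\cE(d,m)$ this gives Szpiro's inequality
\begin{equation}\label{szpiro}
N-2d=10d-m\geq2-2g .
\end{equation}
We now apply the lemma to derivations in the direction of the parameters.

\begin{proposition}\label{dimension}
Let $\cL$ be a line bundle of degree $d$ on $C_k$, and let $k'\supset k$ be an algebraically closed field. Let $(A,B)$ be an everywhere minimal pair of sections of $\cL^4$ and $\cL^6$ on $C_{k'}$, with $W\neq0$ and with conductor of degree $N$. Then the coordinates of $A$ and $B$, in bases defined over $k$, generate a field of transcendence degree at most $N-2d+2g+2$ over $k$.
\end{proposition}

\begin{proof}
Let $P_1,\dots,P_s\in C(k')$ be the zeros of $\Delta$, with indices $\iota_1,\dots,\iota_s$. Let $F\subset k'$ be generated over $k$ by the coordinates of $A$, $B$ and the $P_i$. As $k$ is perfect, the transcendence degree of $F$ equals $\dim_F\Der_k(F)$. We bound this dimension.

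A derivation $D\in\Der_k(F)$ extends to the structure sheaf of $C_F$ by acting trivially on that of $C_k$. It acts in the same way on sections of powers of $\cL$. Put
$$\Theta(D)=2A\,DB-3B\,DA\in H^0(C_F,\cL^{10}).$$
For each $i$, choose a function $t_i\in k(C)$ that is regular and \'etale at the image of $P_i$ in $C_k$, and trivialize $\cL$ near that image. Then $z_i=t_i-t_i(P_i)$ is a uniformizer at $P_i$. Set $\tau_i(D)=D(t_i(P_i))\in F$. The derivation $D+\tau_i(D)\,d/dt_i$ kills $z_i$, so Lemma \ref{local} gives
\begin{equation}\label{vanishing}
\ord_{P_i}\Big(\Theta(D)+\tau_i(D)\frac{W}{dt_i}\Big)\geq\iota_i+1 .
\end{equation}

We know that $\ord_{P_i}W\geq\iota_i$. Let $J$ be the set of $i$ for which this inequality is strict, and put
$$\cM=\cL^{10}\Big(-\sum_i\iota_iP_i-\sum_{i\in J}P_i\Big),\qquad \deg\cM=N-2d-|J| .$$
By \eqref{vanishing}, $\Theta(D)$ is a section of $\cM$. Since $W$ is a nonzero section of $\cM\otimes\Omega^1_C$, we have $\deg\cM\geq2-2g$. Therefore
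$$h^0(\cM)\leq\max(0,\deg\cM+1)\leq\deg\cM+2g+1 .$$
So the target of the $F$-linear map
$$\Der_k(F)\longrightarrow H^0(C_F,\cM)\oplus F^{J},\qquad D\longmapsto\big(\Theta(D),(\tau_i(D))_{i\in J}\big)$$
has dimension at most $N-2d+2g+1$. It remains to show that the kernel has dimension at most $1$.

Let $D$ be in the kernel. For $i\notin J$, the inequality \eqref{vanishing} forces $\tau_i(D)=0$. Hence every $\tau_i(D)$ vanishes. It follows that $D$ preserves the maximal ideal at each $P_i$. Because $t_i$ is \'etale, it also follows that $D$ kills the coordinates of $P_i$. As $\Theta(D)=0$, we can define
$$f=\frac{DA}{2A}=\frac{DB}{3B}.$$
This rational function is regular at each $P_i$, since $D$ does not decrease orders there. It is regular at every other point, since $A$ or $B$ is a unit there. Thus $f\in F$. If $f=0$, then $D$ kills all the generators of $F$, so $D=0$. Hence $D\mapsto f$ embeds the kernel into $F$.
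\end{proof}

\subsection{Counting curves}

We use two standard facts. If a closed subset of $\mathbb{A}^r_k$ is defined by polynomials of degree at most $3$, then the degrees of its irreducible components add up to at most $3^r$ \cite[Proposition 2.3]{HS82}. An irreducible closed subset of dimension $e$ and degree $\delta$ contains at most $\delta q^e$ points of $\F_q^r$ \cite{LR15}. Consequently,
\begin{equation}\label{bezout}
|Y\cap\F_q^r|\leq3^rq^{\dim Y}
\end{equation}
whenever $Y$ is open in a closed subset of $\mathbb{A}^r_k$ defined in degrees at most $3$.

\begin{proposition}\label{curves}
For every $q$ we have $|\cE(d,m)|\ll3^{107d}q^{10d-m}$.
\end{proposition}

\begin{proof}
We may assume $d\geq2$. Put $N=12d-m$, and let $\ell$ be the least integer with $2^\ell>12d$. Take $E\in\cE(d,m)$, with data $(\cL,A,B)$. For $0\leq i\leq\ell$ let
$$T_i=\sum_v\big\lfloor2^{-i}\ord_v\Delta\big\rfloor\,v,$$
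and let $R_i$ be the reduced divisor with the same support as $T_i$. Let $G\leq R_0$ be the sum of the additive places. Then $T_\ell=0$, $\deg T_i\leq12d/2^i$, and
$$0\leq T_i-2T_{i+1}\leq R_i,\qquad R_{i+1}\leq R_i\leq T_i .$$
Call the list of isomorphism classes of $\cL$, $\cO(T_i)$, $\cO(R_i)$ and $\cO(G)$ the \emph{type} of $E$. There are at most $((12d+1)h)^{2\ell+4}=e^{o(d)}$ types.

Fix a type, and fix line bundles representing it, with $\cL^{12}$ representing $\cO(T_0)$. Choose sections $t_i,r_i,\alpha$ of these bundles over $\F_q$, with divisors $T_i,R_i,G$ and with $t_0=\Delta$. Dividing, we obtain further sections $s_i,u_i,w_i,\beta,\gamma$, of line bundles fixed by the type, such that
\begin{equation}\label{system}
\begin{gathered}
t_0=4A^3+27B^2,\qquad t_0=r_0\gamma,\qquad r_0=\alpha\beta,\\
t_i=s_it_{i+1}^2,\qquad r_i=s_iu_i,\qquad r_i=r_{i+1}w_i\qquad(0\leq i<\ell).
\end{gathered}
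\end{equation}

Now regard the coordinates of all these sections, including $A$ and $B$, as unknowns. The equations \eqref{system} have degree at most $3$. A line bundle of degree $e\geq0$ has at most $e+1$ independent sections. The degrees add up to $10d$ for $A$ and $B$. They add up to at most $24d$ for each of the three lists $(t_i)$, $(r_i)$, $(s_i,u_i)$, and to at most $12d$ for each of the two lists $(w_i)$, $(\alpha,\beta,\gamma)$. So there are at most $106d+O(\log d)$ unknowns.

Let $Y$ be the open subset of the solution set on which
\begin{itemize}
\item all the sections are nonzero, and $W\neq0$;
\item $(A,B)$ is everywhere minimal;
\item $A$ and $\beta$ have no common zero.
\end{itemize}
Every curve of the given type comes from an $\F_q$-point of $Y$.

Consider a point of $Y$ over any algebraically closed field. The section $t_\ell$ has no zeros. By descending induction, every zero of $t_i$ is a zero of $r_i$. So every zero of $\Delta$ is a zero of $\alpha$ or of $\beta$, and at a zero of $\beta$ the reduction is not additive. The conductor therefore has degree at most $2\deg\alpha+\deg\beta=N$.

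Moreover, each of the $O(\log d)$ auxiliary sections divides $\Delta$. Given $(A,B)$, it is therefore determined up to a scalar and finitely many choices. Applying Proposition \ref{dimension} at the generic points of $Y$, we obtain
$$\dim Y\leq N-2d+O(\log d).$$
By \eqref{bezout}, the number of curves of the given type is at most $3^{106d}q^{N-2d}e^{o(d)}$. Summing over the types proves the proposition.
\end{proof}

\subsection{Selmer group and the tame fundamental group}

\begin{lemma}\label{tame}
If $E$ has bad reduction at exactly $s$ points of $C(k)$, then $|\Sel_n(E)|\leq n^{2(2g+s+1)}$.
\end{lemma}

\begin{proof}
Let $C'\subset C$ be the locus of good reduction. Since $p\nmid n$, the module $E[n]$ and all Selmer classes are unramified on $C'$. Since $p\geq5$, wild inertia acts trivially on $E[n]$. A cocycle therefore restricts to a homomorphism on wild inertia, and this homomorphism is zero because $p\nmid n$. So $\Sel_n(E)\subset H^1(\pi_1^{\mathrm{tame}}(C'),E[n])$. The group $\pi_1^{\mathrm{tame}}(C')$ is topologically generated by $2g+s+1$ elements, and a cocycle is determined by its values on them.
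\end{proof}

As $s\leq12d$, Proposition \ref{curves} and Lemma \ref{tame} give the result of this section.

\begin{corollary}\label{large}
Put $c_0=3^{107}5^{24}$. For every $q$,
$$\sum_{E\in\cE(d,m)}|\Sel_n(E)|\ll c_0^{\,d}\,q^{10d-m}.$$
\end{corollary}

\section{Elliptic curves of small index}

The factor $c_0^{\,d}$ makes Corollary \ref{large} useless when $m$ is small compared with $d$. In this section we prove the following estimate, which holds for every $q$.

\begin{proposition}\label{small}
There is an absolute constant $\varepsilon>0$ such that for $m\leq\varepsilon d$,
$$\sum_{E\in\cE(d,m)}|\Sel_n(E)|\ll q^{10d-11m/12}.$$
\end{proposition}

\subsection{Local densities}

Let $\Sigma_v(i)\subset\cO_v^2$ be the set of minimal pairs with $\Delta\neq0$ and index $i$, and let $\mu_v(i)$ be its volume. On this set $\ord_v\Delta\leq i+2$, so it is a union of cosets modulo $\varpi_v^{i+6}$.

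Put $u=|v|^{-1}$. The volumes of the reduction types are as follows, where $\nu\geq1$.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|c|c||c|c|c}
type & index & volume & type & index & volume\\ \hline
$\mathrm{I}_0$ & $0$ & $1-u$ & $\mathrm{I}_0^*$ & $4$ & $(1-u)u^5$\\
$\mathrm{I}_\nu$ & $\nu-1$ & $(1-u)^2u^\nu$ & $\mathrm{I}_\nu^*$ & $\nu+4$ & $(1-u)^2u^{\nu+5}$\\
$\mathrm{II}$ & $0$ & $(1-u)u^2$ & $\mathrm{IV}^*$ & $6$ & $(1-u)u^7$\\
$\mathrm{III}$ & $1$ & $(1-u)u^3$ & $\mathrm{III}^*$ & $7$ & $(1-u)u^8$\\
$\mathrm{IV}$ & $2$ & $(1-u)u^4$ & $\mathrm{II}^*$ & $8$ & $(1-u)u^9$
\end{tabular}
\end{center}
For $\mathrm{I}_0$ and $\mathrm{I}_\nu$ this follows from the fact that the curve $\Delta=0$ has $|v|$ points over the residue field and is smooth away from the origin. The types $\mathrm{I}_0^*$ and $\mathrm{I}_\nu^*$ are obtained from these by $(A,B)\mapsto(\varpi_v^2A,\varpi_v^3B)$. The other types are defined by the orders of $A$ and $B$. We read off that
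\begin{equation}\label{density}
\mu_v(0)=1-|v|^{-2},\qquad 0<\mu_v(i)\leq3|v|^{-i-1}\quad(i\geq1).
\end{equation}

\subsection{Genus one models and the Kostant section}

Let $\Gamma=\GL_r\times\GL_n$ act on the space $V$ of genus one models of degree $n$, and let $\chi$ be the character of $\Gamma$ given in the following table. Here $V_1$ and $V_2$ are the standard representations of the two factors.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|c|c|c|c}
$n$ & $r$ & $V$ & $\chi(g_1,g_2)$ & $\dim V$\\ \hline
$2$ & $1$ & $V_1^{\otimes2}\otimes\Sym^4V_2$ & $\det g_1\det g_2$ & $5$\\
$3$ & $1$ & $V_1\otimes\Sym^3V_2$ & $\det g_1\det g_2$ & $10$\\
$4$ & $2$ & $V_1\otimes\Sym^2V_2$ & $\det g_1\det g_2$ & $20$\\
$5$ & $5$ & $V_1\otimes\wedge^2V_2$ & $\det g_1(\det g_2)^2$ & $50$
\end{tabular}
\end{center}
In each case $\dim V=r^2+n^2$ and $\det V=\chi^{10}$. Put $\Gamma^1=\ker\chi$. Let $Z\cong\mathbb{G}_m$ be the group of scalars $(z^{-3},z)$ if $n=3$, and $(z^{-2},z)$ otherwise. It lies in $\Gamma^1$ and acts trivially on $V$.

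We need the following results; see \cite{Fis08} and \cite[\S4]{BH16} for (a)--(c), and \cite{CFS10,Fis13} for (d). The field $F$ is arbitrary of characteristic not dividing $6n$.

\begin{itemize}
\item[(a)] There are polynomials $A,B$ on $V$, defined over $\Z[1/6]$, with $A(\gamma x)=\chi(\gamma)^4A(x)$ and $B(\gamma x)=\chi(\gamma)^6B(x)$. If $\Delta(x)\neq0$, then $x$ defines a smooth genus one curve with a divisor class $H$ of degree $n$. Its Jacobian is $Y^2=X^3+A(x)X+B(x)$.

\item[(b)] Let $E$ be the elliptic curve given by $(A,B)\in F^2$. The models with invariants $(A,B)$ form a single geometric orbit of $\Gamma^1/Z$, with stabilizer $E[n]$. The $\Gamma^1(F)$-orbits among them inject into $H^1(F,E[n])$, the class of $x$ being the torsor of points $P$ with $nP\sim H$. For $F=K$ the image contains $\Sel_n(E)$.

\item[(c)] The Weierstrass models give a Kostant section $\kappa:\mathbb{A}^2\to V$ over $\Z[1/6]$. The model $\kappa(A,B)$ has invariants $(A,B)$, and its class is trivial when $\Delta\neq0$. There is a cocharacter $\psi$ of $\Gamma$ with $\chi(\psi(u))=u$ and $\psi(u)\kappa(A,B)=\kappa(u^4A,u^6B)$.

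\item[(d)] If $x\in V(K_v)$ has $\Delta(x)\neq0$ and its curve has a $K_v$-point, then $x$ is $\Gamma(K_v)$-equivalent to an element of $V(\cO_v)$ whose invariants form a minimal pair.
\end{itemize}

\begin{definition}
For $n=2,3,5$, a class in $H^1(F,E[n])$ is \emph{generic} if it is nonzero. For $n=4$, it is \emph{generic} if its image in $H^1(F,E[2])$ under multiplication by $2$ is nonzero. A model is \emph{generic} if $\Delta\neq0$ and its class is generic.
\end{definition}

Generic models are called strongly irreducible in \cite{BS13a,BS13b}. Being generic, and having trivial class, are properties of the $\Gamma(F)$-orbit of a model.

\begin{lemma}\label{kostant}
Let $\Omega_v(i)=\Gamma(\cO_v)\cdot\kappa(\Sigma_v(i))$. The image of $\Omega_v(i)$ in $V(\cO_v/\varpi_v^{i+6})$ has density at most $\mu_v(i)$.
\end{lemma}

\begin{proof}
Put $R=\cO_v/\varpi_v^{i+6}$. By the last assertion of (c), we have $\Omega_v(i)=\Gamma^1(\cO_v)\cdot\kappa(\Sigma_v(i))$. The image of $\Sigma_v(i)$ in $R^2$ has $\mu_v(i)|R|^2$ elements, and
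$$|\Gamma^1(R)/Z(R)|=|\SL_r(R)|\,|\PGL_n(R)|\leq|R|^{\dim V-2}.$$
Multiplying these two numbers gives the result.
\end{proof}

\subsection{Selmer elements and sections of vector bundles}

A $\Gamma$-bundle $\cP$ on $C$ is a pair $(\cP_1,\cP_2)$ of vector bundles of ranks $r$ and $n$. It has an associated vector bundle $V(\cP)$ and an associated line bundle $\chi(\cP)$. The invariants of a section of $V(\cP)$ are sections of $\chi(\cP)^4$ and $\chi(\cP)^6$.

Let $\mathrm{Bun}(d)$ be the set of isomorphism classes of $\Gamma$-bundles with $\deg\chi(\cP)=d$ and $0\leq\deg\cP_2<n$. For an effective divisor $I=\sum\iota_vv$, let $\cS_I(\cP)$ be the set of $x\in H^0(C,V(\cP))$ such that
\begin{itemize}
\item $x$ is generic over $K$;
\item the invariants of $x$ form an everywhere minimal pair of index $I$;
\item $x\in\Omega_v(\iota_v)$ for every $v$ in the support of $I$.
\end{itemize}
The last condition does not depend on the local trivialization of $\cP$. The sets $\cS_I(\cP)$ are stable under $\Aut(\cP)$, and they are disjoint for distinct $I$.

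For a curve $E$ of index $I$, let $b_n(E)$ be the number of generic elements of $\Sel_n(E)$ that are trivial in $H^1(K_v,E[n])$ for every $v$ in the support of $I$.

\begin{lemma}\label{bundles}
We have
$$\sum_{E\in\cE(d;I)}b_n(E)\ll\sum_{\cP\in\mathrm{Bun}(d)}\frac{|\cS_I(\cP)|}{|\Aut(\cP)|}.$$
\end{lemma}

\begin{proof}
Let $\xi$ be an element counted by $b_n(E)$, and represent it by $x\in V(K)$, using (b). By (d), there are $\gamma_v\in\Gamma(K_v)$, almost all equal to $1$, such that $\gamma_vx$ is integral with minimal invariants. At a place in the support of $I$ the class of $\gamma_vx$ is trivial. By (b) and (c), we may then choose $\gamma_v$ so that $\gamma_vx\in\kappa(\Sigma_v(\iota_v))$.

The lattices $\gamma_v^{-1}(\cO_v^r\oplus\cO_v^n)$ define a $\Gamma$-bundle $\cP$ with $\chi(\cP)\cong\cL$, and $x\in\cS_I(\cP)$. Twisting $\cP$ by a $Z$-bundle changes neither $V(\cP)$ nor $\chi(\cP)$. So we can arrange that $\cP\in\mathrm{Bun}(d)$.

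The isomorphism class of $(\cP,x)$ determines $E$, and it determines $\xi$ up to $\Aut(E)=\{\pm1\}$. The stabilizer of $x$ in $\Gamma(K)/Z(K)$ has order at most $2n^2$, and $\Aut(\cP)\cap Z(K)=\F_q^\times$. Hence the $\Aut(\cP)$-orbit of $x$ has at least $|\Aut(\cP)|/(2n^2(q-1))$ elements. The lemma follows.
\end{proof}

\subsection{Flags and automorphism groups}

We recall the reduction theory that we need (cf.\ \cite{Har69}). Every vector bundle on $C$ has a full flag of subbundles whose successive quotients have degrees $a_1,a_2,\dots$ with $a_{i+1}\leq a_i+2g$. To construct one, take a line subbundle of maximal degree and repeat in the quotient. If $a_{i+1}>a_i+2g$, the Riemann--Roch theorem would give a line subbundle of degree greater than $a_i$ in the corresponding subquotient of rank $2$, contrary to maximality.

For each $\cP\in\mathrm{Bun}(d)$, fix such flags in $\cP_1$ and $\cP_2$. This is a reduction of $\cP$ to the upper triangular Borel subgroup of $\Gamma$. Let $\lambda=\lambda(\cP)$ be the vector of degrees of the successive quotients, after subtracting the mean in each of the two factors. It lies in a fixed lattice in the real cocharacter space of $\SL_r\times\SL_n$, within bounded distance of the dominant cone. Given $d$ and $\lambda$, there are at most $n$ possibilities for the vector of degrees.

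Let $2\rho$ be the sum of the positive roots. Then
\begin{equation}\label{mass}
\sum_{\substack{\cP\in\mathrm{Bun}(d)\\ \lambda(\cP)=\lambda}}\frac1{|\Aut(\cP)|}\ll q^{-\langle2\rho,\lambda\rangle}.
\end{equation}
Indeed, the left side is at most the analogous sum over flagged bundles. The extensions of a line bundle $\cM$ by a flagged bundle $\mathcal{G}$ have total weight
$$\frac{|H^1(C,\mathcal{G}\otimes\cM^{-1})|}{|H^0(C,\mathcal{G}\otimes\cM^{-1})|}.$$
By induction and the Riemann--Roch theorem, the flagged bundles with degrees $a_1,\dots,a_s$ have total weight $(h/(q-1))^s\prod_{i<j}q^{-(a_i-a_j+1-g)}$. This gives \eqref{mass}.

Let $\Phi$ be the set of weights of the diagonal torus on $V$. Each has multiplicity one. Write $w\leq w'$ if $w'-w$ is a sum of positive roots, and let $w_0$ be the lowest weight. We call $U\subset\Phi$ a \emph{lower set} if $w\leq w'\in U$ implies $w\in U$. In that case the span $V_U$ of the weight spaces outside $U$ is stable under the Borel subgroup, so it defines a subbundle $V_U(\cP)$ of $V(\cP)$. This subbundle has a filtration whose quotients are line bundles indexed by the weights $w\notin U$. Since $\det V=\chi^{10}$, their degrees are
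\begin{equation}\label{degrees}
d_w=\eta d+\langle w,\lambda\rangle,\qquad\text{where }\eta=\frac{10}{\dim V}\geq\frac15\quad\text{and}\quad\sum_{w\in\Phi}d_w=10d .
\end{equation}

The very unstable bundles are controlled by the inequality with which Bhargava and Shankar cut off the cusp.

\begin{proposition}[Bhargava--Shankar]\label{cusp}
There is an absolute constant $c_1>0$ with the following property. Let $U$ be a nonempty lower set such that $V_U(K)$ contains a generic model. Then
\begin{equation}\label{cuspinequality}
\sum_{w\notin U}\big(\eta+\langle w,\lambda\rangle\big)-\langle2\rho,\lambda\rangle\leq10-c_1
\end{equation}
for every dominant real cocharacter $\lambda$ such that $\eta+\langle w,\lambda\rangle\geq0$ for all $w\notin U$.
\end{proposition}

\begin{proof}
We first reduce to a statement over $\Q$. Let $S$ be the locus $\Delta\neq0$ in $V_U$ over $\Z[1/6n]$. Over $S$ there is a finite \'etale cover whose fiber at $x$ has a rational point exactly when $x$ is not generic. It is the torsor of (b) if $n$ is prime, and the induced $E[2]$-torsor if $n=4$. By hypothesis this cover has no section. As $S$ is normal and irreducible, it has no section over the generic point either. By Hilbert's irreducibility theorem, $V_U(\Z)$ contains a model that is generic over $\Q$ and whose coordinates outside $U$ are all nonzero.

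For $n=2$ there is no such $U$, since a binary quartic whose first coefficient vanishes has a rational root. For $n=3,4,5$, these sets $U$ index the parts of the cusp treated in \cite[\S2]{BS15b}, \cite[\S3.2, Table 1]{BS13a} and \cite[\S3.3]{BS13b}. In the notation of those papers, the left side of \eqref{cuspinequality} is $12$ times the exponent of $X$ in the integrand for that part of the cusp. They bound it by adding nonnegative multiples of the quantities $\eta+\langle w,\lambda\rangle$ with $w\notin U$, and in every case they obtain an exponent less than $5/6$. This is \eqref{cuspinequality}. The same combinatorial input is used over global fields in \cite[\S\S4--5]{BSW26}.
\end{proof}

\subsection{Counting}

\begin{proof}[Proof of Proposition \ref{small}]
We may assume that $d$ is large in terms of $K$, and that $m\leq d/80$. We estimate the right side of Lemma \ref{bundles} for the divisors $I$ of degree $m$.

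Let $x$ be a generic section of $V(\cP)$, and let $U$ be the largest lower set such that $x$ is a section of $V_U(\cP)$. If $w$ is minimal in $\Phi\setminus U$, then $x$ has nonzero image in the line bundle $V_U(\cP)/V_{U\cup\{w\}}(\cP)$, so $d_w\geq0$. Since $\lambda$ is within bounded distance of the dominant cone, it follows that
\begin{equation}\label{sections}
d_w\geq-O(1)\quad(w\notin U),\qquad h^0(V_U(\cP))\leq\sum_{w\notin U}d_w+O(1).
\end{equation}

By (b), the model $x$ has closed orbit and finite stabilizer under $\SL_r\times\SL_n$. By the Hilbert--Mumford criterion, $0$ is an interior point of the convex hull of the restrictions to that group of the weights outside $U$. Together with \eqref{degrees} and \eqref{sections}, this gives $\|\lambda\|\ll d$. Hence only $O(d^8)$ values of $\lambda$ occur. We divide the pairs $(\cP,x)$ into three cases.

\medskip
\textbf{Case 1:} $U\neq\emptyset$. We can choose a dominant $\lambda'=\lambda+O(1)$ and a number $d'=d+O(1)$ such that $\eta d'+\langle w,\lambda'\rangle\geq0$ for all $w\notin U$. Proposition \ref{cusp}, applied to $\lambda'/d'$, gives
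$$\sum_{w\notin U}d_w-\langle2\rho,\lambda\rangle\leq(10-c_1)d+O(1).$$
By \eqref{mass} and \eqref{sections}, this case contributes $O(d^8q^{(10-c_1)d})$ for all $I$ together.

\medskip
\textbf{Case 2:} $U=\emptyset$ and $\langle w_0,\lambda\rangle<-\eta d/2$. On the dominant cone, $-w_0$ is bounded by a fixed multiple of $2\rho$. So $\langle2\rho,\lambda\rangle\geq c_2d-O(1)$ for an absolute constant $c_2>0$. By \eqref{degrees} and \eqref{sections} we have $h^0(V(\cP))\leq10d+O(1)$. This case therefore contributes $O(d^8q^{(10-c_2)d})$ for all $I$ together.

\medskip
\textbf{Case 3:} $U=\emptyset$ and $\langle w_0,\lambda\rangle\geq-\eta d/2$. Now $d_w\geq d/10-O(1)$ for every $w$. The divisor
$$M=\sum_{\iota_v>0}(\iota_v+6)\,v$$
has degree at most $7m\leq7d/80$. Thus $d_w-\deg M>2g-2$ for every $w$, and $H^1(C,V(\cP)(-M))=0$. It follows that $h^0(V(\cP))=10d+O(1)$, and that the sections of $V(\cP)$ are equidistributed modulo $M$. By Lemma \ref{kostant},
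$$|\cS_I(\cP)|\ll q^{10d}\prod_{\iota_v>0}\mu_v(\iota_v).$$
The sum of \eqref{mass} over all $\lambda$ converges. So for each $I$ this case contributes $O\big(q^{10d}\prod_{\iota_v>0}\mu_v(\iota_v)\big)$.

\medskip
The sections of $\cL^4\oplus\cL^6$ are also equidistributed modulo $M$, so $|\cE(d;I)|$ satisfies the bound of Case 3. We apply the three cases in degree $2$ as well as in degree $n$. We conclude that there are an absolute constant $c>0$ and numbers $e(d,I)\geq0$ with
\begin{equation}\label{combined}
\sum_{E\in\cE(d;I)}\big(1+b_2(E)+b_n(E)\big)\ll q^{10d}\prod_{\iota_v>0}\mu_v(\iota_v)+e(d,I)
\end{equation}
and $\sum_{\deg I=m}e(d,I)\ll q^{(10-c)d}$.

It remains to pass to the full Selmer group. Let $\omega(I)$ be the number of places in the support of $I$. We have $|E(K_v)/nE(K_v)|=|E(K_v)[n]|\leq n^2$. So the classes that are trivial at these places form a subgroup of $\Sel_n(E)$ of index at most $n^{2\omega(I)}$. For prime $n$, this subgroup has $1+b_n(E)$ elements.

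For $n=4$, a non-generic Selmer class is the image of a class in $H^1(K,E[2])$. That class has the same image in each $H^1(K_v,E)$, so it lies in $\Sel_2(E)$. Thus the subgroup has at most $|\Sel_2(E)|+b_4(E)$ elements. In all cases
$$|\Sel_n(E)|\leq64^{\omega(I)}\big(1+b_2(E)+b_n(E)\big).$$

We multiply \eqref{combined} by $64^{\omega(I)}$ and sum over $I$. By \eqref{density},
$$\sum_{\deg I=m}64^{\omega(I)}\prod_{\iota_v>0}\mu_v(\iota_v)\leq q^{-11m/12}\prod_v\Big(1+192\sum_{i\geq1}|v|^{-1-i/12}\Big)\ll q^{-11m/12}.$$
Since $q\geq5$, we have $64^{\omega(I)}\leq q^{3m}$. So the terms $e(d,I)$ contribute $O(q^{(10-c)d+3m})$, which is $O(q^{10d-m})$ when $m\leq cd/4$. The proposition follows with $\varepsilon=\min(1/80,\,c/4)$.
\end{proof}

\section{Proof of main theorems}

\subsection{The uniform estimate}

\begin{proof}[Proof of Theorem \ref{uniform}]
Put $q_0=c_0^{12/\varepsilon}$. If $m\leq\varepsilon d$, the estimate is Proposition \ref{small}. If $m>\varepsilon d$, then $c_0^{\,d}\leq c_0^{\,m/\varepsilon}\leq q^{m/12}$, and the estimate follows from Corollary \ref{large}.
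\end{proof}

From now on we assume that $q\geq q_0$.

\subsection{Curves with a fixed index}

A \emph{congruence family} $\cF$ is given by a finite set $S$ of places and, for each $v\in S$, a nonempty compact open set $\Sigma_v\subset\cO_v^2$ of minimal pairs. We require $\Sigma_v$ to be stable under $(A,B)\mapsto(u^4A,u^6B)$ for $u\in\cO_v^\times$. The family consists of all elliptic curves whose minimal pair lies in $\Sigma_v$ for each $v\in S$, including those with $j\in K^p$. Let $\cF(d)$ be the set of its members of height $d$, and put
$$\nu(\cF)=\prod_{v\in S}\vol(\Sigma_v)\prod_{v\notin S}(1-|v|^{-10}),\qquad c_K=\frac{2hq^{2-2g}}{q-1}.$$
Then
\begin{equation}\label{heightcount}
|\cF(d)|=\big(c_K\nu(\cF)+o(1)\big)q^{10d}.
\end{equation}
Indeed, for large $d$ each of the $h$ line bundles of degree $d$ carries $q^{10d+2-2g}$ pairs $(A,B)$, and they are equidistributed modulo any fixed divisor. The nonzero pairs that fail to be minimal at some place of degree greater than $R$ number $O(q^{10d-9R})$. The pairs with $AB\Delta=0$ number $O(q^{6d})$. Every remaining curve arises from $(q-1)/2$ pairs.

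The height used in \cite{BSW26} depends on a choice of places at infinity. For a single place $\infty$, it is
$$H_\infty(E)=q^{d}\,|\infty|^{-\theta},\qquad\theta=\min\Big(\frac{\ord_\infty A}4,\frac{\ord_\infty B}6\Big)\in\tfrac1{12}\Z\cap[0,1),$$
where $(A,B)$ is minimal at $\infty$. Theorem \ref{height} says that, for $\infty\notin S$, the average of $|\Sel_n(E)|$ over the curves in $\cF$ with $H_\infty(E)\leq X$ tends to $\sigma(n)$ as $X\to\infty$. We need a version for curves of height exactly $d$.

\begin{lemma}\label{shell}
As $d\to\infty$, the following hold.
\begin{itemize}
\item[i)] For every congruence family $\cF$, we have $\sum_{E\in\cF(d)}\big(|\Sel_n(E)|-\sigma(n)\big)=o(q^{10d})$.
\item[ii)] The sum of $|\Sel_n(E)|$ over the curves of height $d$ with $j(E)\in K^p$ is $o(q^{10d})$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a place $\infty_0$. A curve of height $d$ has $H_{\infty_0}\leq q^d$, and a curve with $H_{\infty_0}\leq q^d$ has height at most $d+\deg\infty_0$. So Theorem \ref{height} and \eqref{heightcount} give
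\begin{equation}\label{upper}
\limsup_{d\to\infty}\ q^{-10d}\sum_{E\in\cF'(d)}|\Sel_n(E)|\ll\nu(\cF')
\end{equation}
for every congruence family $\cF'$ with no condition at $\infty_0$. The implied constant depends only on $K$ and $\infty_0$.

For i), choose a place $\infty\notin S\cup\{\infty_0\}$ of degree prime to $6$. Then $\theta\deg\infty$ is an integer only when $\theta=0$. Hence $H_\infty(E)=q^d$ if and only if $E$ has height $d$ and does not have additive reduction at $\infty$. Apply Theorem \ref{height} to the ranges $H_\infty\leq q^d$ and $H_\infty<q^d$, and subtract. This shows that these curves contribute $o(q^{10d})$ to the sum in i). By \eqref{upper}, the curves with additive reduction at $\infty$ contribute $O(|\infty|^{-2}q^{10d})+o(q^{10d})$. Since $\deg\infty$ can be taken arbitrarily large, i) follows.

For ii), fix a place $v\neq\infty_0$. For each $e\geq1$, the condition $\ord_vW\geq e$ on minimal pairs defines a congruence family that contains every curve with $j\in K^p$. As $e\to\infty$, its local volume tends to the volume of the set of minimal pairs with $W=0$.

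For a fixed $A\neq0$, the solutions $B\in\cO_v$ of $W=0$ form a closed subgroup. Its nonzero elements satisfy $B^2/A^3\in K_v^p$, and so $2\ord_vB\equiv3\ord_vA\pmod p$. This subgroup is therefore not open, and it has volume zero. Now ii) follows from \eqref{upper}.
\end{proof}

For an effective divisor $I=\sum\iota_vv$, put $\mu(I)=\prod_v\mu_v(\iota_v)$, where the product is over all places. By \eqref{density}, we have $\mu(I)>0$.

\begin{proposition}\label{fixed}
Fix an effective divisor $I$. As $d\to\infty$,
$$|\cE(d;I)|=\big(c_K\mu(I)+o(1)\big)q^{10d},\qquad\sum_{E\in\cE(d;I)}|\Sel_n(E)|=\big(\sigma(n)c_K\mu(I)+o(1)\big)q^{10d}.$$
\end{proposition}

\begin{proof}
Let $R\geq\deg I$, and let $\cF_R$ be the congruence family given by the sets $\Sigma_v(\iota_v)$ at the places of degree at most $R$. Then $\cE(d;I)\subset\cF_R(d)$. A curve in the complement either has $j\in K^p$, or lies in $\cE(d,m)$ for some $m>R$. By Lemma \ref{shell} ii) and Theorem \ref{uniform}, the sum of $|\Sel_n(E)|$ over the complement is
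$$O(q^{10d-11R/12})+o(q^{10d}).$$
The same bound holds for the size of the complement. We apply \eqref{heightcount} and Lemma \ref{shell} i) to $\cF_R$, and then let $R\to\infty$. Since $\nu(\cF_R)\to\mu(I)$, both formulas follow.
\end{proof}

\subsection{Average size of Selmer groups}

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to let $N\to\infty$ in a fixed class $a$ modulo $12$. The set $\cE(N)$ is the disjoint union of the sets $\cE(d,m)$, where $m\equiv-a\pmod{12}$ and $d=(N+m)/12$. Hence
$$q^{-5N/6}\sum_{E\in\cE(N)}|\Sel_n(E)|=\sum_{m\equiv-a\ (12)}q^{5m/6}\Big(q^{-10d}\sum_{E\in\cE(d,m)}|\Sel_n(E)|\Big).$$
By Theorem \ref{uniform}, the term indexed by $m$ is $O(q^{-m/12})$, uniformly in $N$. There are finitely many effective divisors of degree $m$, so Proposition \ref{fixed} gives the limit of each term. By dominated convergence, the whole sum tends to $\sigma(n)c(a)$, where
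$$c(a)=c_K\sum_{\deg I\equiv-a\ (12)}q^{5\deg I/6}\mu(I)<\infty .$$
The same argument with $1$ in place of $|\Sel_n(E)|$ shows that
\begin{equation}\label{denominator}
q^{-5N/6}|\cE(N)|\longrightarrow c(a).
\end{equation}
Finally $c(a)>0$, because $C$ has effective divisors of every large degree. Taking the ratio proves the theorem.
\end{proof}

\begin{remark}
Including the isotrivial curves does not change the limit. Such a curve is a twist of order dividing $4$ or $6$ of one of finitely many constant curves, and all its bad reduction is additive. So there are $O((6q)^{N/2})$ of them with conductor of degree $N$. By Lemma \ref{tame}, each has $|\Sel_n|\ll25^{N/2}$. The total is $o(q^{5N/6})$ for $q\geq q_0$.
\end{remark}

\subsection{Ranks}

The passage from the $5$-Selmer average to ranks follows \cite{BS13b}.

\begin{proof}[Proof of Corollary \ref{ranks}]
Let $s=s(E)$ be the dimension of $\Sel_5(E)$ over $\F_5$. The rank of $E$ is at most $s$, and the average of $5^s$ is $6+o(1)$. Part i) follows from the inequalities $5^s\geq20s-15$ and $5^s\geq1+24\cdot\mathbf{1}_{s\geq2}$.

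For ii), we first show that $s$ is even for a proportion $1/2+o(1)$ of $\cE(N)$ when $N$ is odd. Twisting by the constant quadratic extension of $K$ is an involution of $\cE(N)$. It replaces the $L$-function $L(E,T)$, which is a polynomial of degree $N+4g-4$, by $L(E,-T)$. So it multiplies the root number by $(-1)^N=-1$. Thus exactly half of the curves in $\cE(N)$ have root number $1$.

By the $\ell$-parity theorem of Trihan and Yasuda \cite{TY14}, the root number is $(-1)^{s_\infty}$, where $s_\infty$ is the corank of the $5^\infty$-Selmer group. If $E(K)[5]=0$, the Cassels--Tate pairing gives $s\equiv s_\infty\pmod2$.

Suppose instead that $E(K)[5]\neq0$. Then $E$ is semistable, so its $j$-map has degree $12d$. This map factors through $X_1(5)$, which has degree $12$ over the $j$-line and has four geometric cusps. Hence $N\leq4d$, that is, $m\geq2N$. By Theorem \ref{uniform} and \eqref{denominator}, these curves form a proportion $o(1)$ of $\cE(N)$. This proves the claim about the parity of $s$.

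Now $5^s\geq1+12s$ for even $s$, and $5^s\geq5+12(s-1)$ for odd $s$. Writing $\bar s$ for the average of $s$, we obtain $6+o(1)\geq12\bar s-3$. So $\bar s\leq3/4+o(1)$.

If $y$ is the proportion of curves with $s=0$, then
$$y+25\Big(\frac12-y\Big)+\frac52\leq6+o(1),$$
so $y\geq3/8-o(1)$. A curve with $s=0$ has rank $0$ and $\Sha(E)[5^\infty]=0$. In odd characteristic, the finiteness of one primary part of $\Sha(E)$ implies the finiteness of $\Sha(E)$ and the full Birch and Swinnerton-Dyer conjecture, by the theorems of Tate \cite{Tat66} and Milne \cite{Mil75}.
\end{proof}

\begin{thebibliography}{BSW26}
\addcontentsline{toc}{section}{References}

\bibitem[BH16]{BH16} M. Bhargava and W. Ho, Coregular spaces and genus one curves, \emph{Camb. J. Math.} 4 (2016).

\bibitem[BS13a]{BS13a} M. Bhargava and A. Shankar, The average number of elements in the 4-Selmer groups of elliptic curves is 7, arXiv:1312.7333.

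\bibitem[BS13b]{BS13b} M. Bhargava and A. Shankar, The average size of the 5-Selmer group of elliptic curves is 6, and the average rank is less than 1, arXiv:1312.7859.

\bibitem[BS15a]{BS15a} M. Bhargava and A. Shankar, Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves, \emph{Ann. of Math.} 181 (2015).

\bibitem[BS15b]{BS15b} M. Bhargava and A. Shankar, Ternary cubic forms having bounded invariants, and the existence of a positive proportion of elliptic curves having rank 0, \emph{Ann. of Math.} 181 (2015).

\bibitem[BSW26]{BSW26} M. Bhargava, A. Shankar and X. Wang, Geometry-of-numbers methods over global fields II: Coregular representations, arXiv:2604.16978.

\bibitem[CFS10]{CFS10} J. Cremona, T. Fisher and M. Stoll, Minimisation and reduction of 2-, 3- and 4-coverings of elliptic curves, \emph{Algebra Number Theory} 4 (2010).

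\bibitem[CK26]{CK26} S. Chan and P. Koymans, Counting elliptic curves by discriminant, arXiv:2611.31390.

\bibitem[Con26]{Con26} Counting elliptic curves over $\Q$ by conductor, preprint, arXiv:2612.24983.

\bibitem[Dao17]{Dao17} Dao Van Thinh, Average size of 2-Selmer groups of Jacobians of hyperelliptic curves over function fields, arXiv preprint, 2017.

\bibitem[dJ02]{dJ02} A. J. de Jong, Counting elliptic surfaces over finite fields, \emph{Mosc. Math. J.} 2 (2002).

\bibitem[DK00]{DK00} W. Duke and E. Kowalski, A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations, \emph{Invent. Math.} 139 (2000).

\bibitem[Fis08]{Fis08} T. Fisher, The invariants of a genus one curve, \emph{Proc. Lond. Math. Soc.} 97 (2008).

\bibitem[Fis13]{Fis13} T. Fisher, Minimisation and reduction of 5-coverings of elliptic curves, \emph{Algebra Number Theory} 7 (2013).

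\bibitem[Har69]{Har69} G. Harder, Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern, \emph{Invent. Math.} 7 (1969).

\bibitem[HLN14]{HLN14} Q. P. Ho, V. B. Le Hung and B. C. Ngo, Average size of 2-Selmer groups of elliptic curves over function fields, \emph{Math. Res. Lett.} 21 (2014).

\bibitem[HS82]{HS82} J. Heintz and C.-P. Schnorr, Testing polynomials which are easy to compute, in \emph{Logic and Algorithmic}, Monogr. Enseign. Math. 30, 1982.

\bibitem[Klo07]{Klo07} R. Kloosterman, Higher Noether--Lefschetz loci of elliptic surfaces, \emph{J. Differential Geom.} 76 (2007).

\bibitem[LR15]{LR15} G. Lachaud and R. Rolland, On the number of points of algebraic sets over finite fields, \emph{J. Pure Appl. Algebra} 219 (2015).

\bibitem[Mil75]{Mil75} J. S. Milne, On a conjecture of Artin and Tate, \emph{Ann. of Math.} 102 (1975).

\bibitem[PS00]{PS00} J. Pesenti and L. Szpiro, In\'egalit\'e du discriminant pour les pinceaux elliptiques \`a r\'eductions quelconques, \emph{Compos. Math.} 120 (2000).

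\bibitem[SSW21]{SSW21} A. N. Shankar, A. Shankar and X. Wang, Large families of elliptic curves ordered by conductor, \emph{Compos. Math.} 157 (2021).

\bibitem[Tat66]{Tat66} J. Tate, On the conjectures of Birch and Swinnerton-Dyer and a geometric analog, \emph{S\'eminaire Bourbaki}, Exp. 306, 1966.

\bibitem[TY14]{TY14} F. Trihan and S. Yasuda, The $\ell$-parity conjecture for abelian varieties over function fields of characteristic $p>0$, \emph{Compos. Math.} 150 (2014).

\bibitem[Wat08]{Wat08} M. Watkins, Some heuristics about elliptic curves, \emph{Experiment. Math.} 17 (2008).

\end{thebibliography}

\end{document}
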